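\documentclass[3p,a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\begin{frontmatter}
\title{Partial regularity for convex problems of linear growth under the Legendre--Hadamard condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A measure that minimizes a convex functional of linear growth under a constant rank differential constraint is shown to be regular near almost every point at which the strict Legendre--Hadamard condition holds. The Hessian of the integrand may have a kernel, so norms are included. In particular, a minimizer of the total variation is real analytic on an open set, outside of which its polar lies in the wave cone. This applies to optimal mass distributions in linear elasticity and to vector-valued maps of least gradient.
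\end{abstract}
\end{frontmatter}

\section{Introduction}

Partial regularity for convex integrals of linear growth goes back to Anzellotti and Giaquinta \cite{AG}: a $BV$ minimizer of $\int F(Du)$ is of class $C^{1,\alpha}$ near each Lebesgue point $x$ of $Du$ at which $F''(\nabla u(x))$ is positive definite. The simplest integrand of linear growth, a norm, never meets this hypothesis, because its Hessian annihilates the radial direction. For scalar functions one can use the coarea formula and the theory of minimal surfaces instead \cite{BDG}. This reduction is not available for maps, nor for tensor fields under other differential constraints. An important case is the mass optimization problem of Bouchitt\'e and Buttazzo \cite{BB}. There the stiffest distribution of an elastic material is obtained as a measure, and one would like to know which part of this measure is a smooth body.

We study the problem
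\begin{equation}\label{prob}
\text{minimize}\quad\int F(x,\mu)\qquad\text{among measures with}\quad\cA\mu=0,
\end{equation}
where $F$ is convex with linear growth and $\cA$ is a differential operator of constant rank. The model case is the total variation,
\begin{equation}\label{prot}
\text{minimize}\quad\int|\mu|\qquad\text{among measures with}\quad\cA\mu=0.
\end{equation}
For $\cA=\operatorname{curl}$ this is the vectorial least gradient problem. For the divergence on symmetric matrices it is the stress formulation of mass optimization.

Let us recall what is known. The theorem of \cite{AG} was extended by Schmidt \cite{Sch} to integrands with a $p$-Laplace type degeneracy at the origin, and by Gmeineder \cite{G1} to symmetric gradients. Strongly quasiconvex integrands of linear growth were treated by Gmeineder and Kristensen \cite{GK} on $BV$, by Gmeineder \cite{G2} on $BD$, and recently by Irving, Li and Rai\c{t}\u{a} \cite{ILR} for operators of constant rank. See \cite{AF,LR} for superlinear growth. A norm is affine along rays, so it is not strongly quasiconvex and these theorems do not apply to \eqref{prot}. At quadratic growth, Strong \cite{Str} proved $C^{1,\alpha}$ regularity for the squared distance to a segment of matrices whose direction has rank at least two. Finally, the \emph{singular} part of any $\cA$-free measure points into the wave cone of $\cA$. This is due to Alberti \cite{Al} for gradients and to De Philippis and Rindler \cite{DR} in general.

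We show that positive definiteness in \cite{AG} can be replaced by the strict Legendre--Hadamard condition at the point under consideration, for every operator of constant rank. For \eqref{prot} this gives a sharp dichotomy: outside an open set on which it is analytic, the \emph{whole} minimizer points into the wave cone, and for wave cone directions no regularity holds. We are not aware of an earlier result of this kind even for \eqref{prot}.

The difficulty is that the energy does not control $\mu$ in the directions in which $F$ degenerates. The missing components have to be recovered from the constraint by a singular integral, and the required $L^1$ estimate is false in general \cite{Or}. We prove that it does hold here, because convexity and coercivity bound the missing components from one side (Lemma \ref{korn}). The use of a sign condition to improve on weak type estimates is known from \cite{DR} and from the higher integrability results \cite{ADHRS,GRS} for fields with values in a cone. See also \cite{AA} for the weak type estimates. Our argument combines this principle with Stein's reverse maximal inequality \cite{St69}. The comparison with a smoothed minimizer comes from \cite{AG}, and the blow-up scheme is the classical one \cite{GM,Ev}.

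\section{Notation and statement of the results}

Let $n\ge2$ and let $\Omega\subset\R^n$ be open. We write $B_r(x)$ for open balls and $B_r=B_r(0)$. Let
\[
\cA=\sum_{|\alpha|=k}A_\alpha\partial^\alpha,\qquad \cA(\xi)=\sum_{|\alpha|=k}A_\alpha\xi^\alpha,
\]
be a nonzero operator of order $k\ge1$ with constant real matrix coefficients, acting on $\R^d$-valued distributions. We assume throughout that the rank of $\cA(\xi)$ is the same for all $\xi\in\R^n\setminus\{0\}$. The \emph{wave cone} is the closed cone
\[
\Lambda=\bigcup_{|\xi|=1}\ker\cA(\xi).
\]

Functions are identified with absolutely continuous measures. For an $\R^d$-valued Radon measure we write $\mu=\mu^a\,dx+\mu^s$, call $d\mu/d|\mu|$ its \emph{polar}, and put $\mu_{x,r}(E)=r^{-n}\mu(x+rE)$. If $G$ is convex with linear growth and $G^\infty(z)=\lim_{t\to\infty}G(tz)/t$, then $G(\mu)$ is the measure
\[
G(\mu)=G(\mu^a)\,dx+G^\infty\Big(\frac{d\mu^s}{d|\mu^s|}\Big)|\mu^s|.
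\]
The measure $F(x,\mu)$ is defined in the same way. The letter $C$ stands for constants whose value may vary.

The integrand $F:\Omega\times\R^d\to\R$ is assumed to satisfy, for some $L\ge1$ and $\beta\in(0,\frac12]$,
\begin{align}
&z\mapsto F(x,z)\ \text{is convex}&&\text{(convexity)},\label{h1}\\
&|z|/L-L\le F(x,z)\le L(1+|z|)&&\text{(linear growth)},\label{h2}\\
&|F(x,z)-F(y,z)|\le L|x-y|^{2\beta}(1+|z|)&&\text{(H\"older dependence on $x$)}.\label{h3}
\end{align}
In particular $F(x,\cdot)$ is $L$-Lipschitz. No differentiability or ellipticity is imposed globally.

\begin{mydef}
The \emph{elliptic set} $\cE$ consists of the pairs $(x,P)\in\Omega\times\R^d$ such that the Hessian $F_{zz}$ exists and is continuous in a neighbourhood of $(x,P)$, and
\begin{equation}\label{LH}
F_{zz}(x,P)z\cdot z>0\quad\text{for all }z\in\Lambda\setminus\{0\}\qquad\text{(Legendre--Hadamard condition)}.
\end{equation}
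\end{mydef}

\begin{mydef}
A \emph{variation} in a ball $B$ is a measure $\nu$ with compact support in $B$, such that $\cA\nu=0$ and $\nu(B)=0$. A Radon measure $\mu$ on $\Omega$ with $\cA\mu=0$ is a \emph{local minimizer} of \eqref{prob} if
\[
\int_BF(x,\mu)\le\int_BF(x,\mu+\nu)
\]
for all balls $B\Subset\Omega$ and all variations $\nu$ in $B$. Its \emph{regular set} $\Omega_0$ consists of the points $x$ near which $\mu$ is a continuous function and for which $(x,\mu(x))\in\cE$.
\end{mydef}

Both $\cE$ and $\Omega_0$ are open. Our main result is the following.

\begin{theo}\label{main}
Let $F$ satisfy \eqref{h1}--\eqref{h3} and let $\mu$ be a local minimizer of \eqref{prob}.
\begin{enumerate}
\item[(i)] If $(x,P)\in\cE$ and $\mu_{x,r_j}$ converges locally weakly$^*$ to the constant $P$ along some sequence $r_j\to0$, then $x\in\Omega_0$. In particular, $\Omega_0$ contains almost every $x$ with $(x,\mu^a(x))\in\cE$.
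\item[(ii)] We have $\mu\in C^{0,\beta}_{\rm loc}(\Omega_0)$.
\item[(iii)] If $x\in\Omega_0$ and $F$ is smooth, respectively real analytic, near $(x,\mu(x))$, then $\mu$ is smooth, respectively real analytic, near $x$.
\end{enumerate}
\end{theo}

Call a norm $\rho$ on $\R^d$ \emph{regular} if it is real analytic away from the origin and $\ker\rho''(z)=\R z$ for $z\ne0$. Every Euclidean norm is regular.

\begin{cor}[minimizers of the total variation]\label{tv}
Let $\rho$ be a regular norm and let $g:\Omega\to\R^d$ be real analytic. Let $\lambda$ be a Radon measure with $\cA\lambda=\cA g$ and $\int_B\rho(\lambda)\le\int_B\rho(\lambda+\nu)$ for all balls $B\Subset\Omega$ and all variations $\nu$ in $B$. Then there is an open set $\Omega_0\subset\Omega$ on which $\lambda$ is a real analytic function with values outside $\Lambda$, and
\[
\frac{d\lambda}{d|\lambda|}\in\Lambda\qquad|\lambda|\text{-a.e. in }\Omega\setminus\Omega_0.
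\]
\end{cor}

\begin{rem}\label{sharp}
No direction can be removed from the exceptional cone. Let $0\ne P\in\ker\cA(\xi)$, and let $\lambda=P\,\gamma(x\cdot\xi)$ for an arbitrary nonnegative Radon measure $\gamma$ on $\R$. Then $\cA\lambda=0$. With $b=\rho'(P)$ we have $\rho(\lambda+\nu)\ge b\cdot(\lambda+\nu)$ and $\rho(\lambda)=b\cdot\lambda$, so $\lambda$ is a local minimizer. It may be purely singular, or a bounded function that is not continuous on any open set.
\end{rem}

For the mass optimization problem \cite{BB}, let $\Omega$ be bounded. Let $\Sigma\subset\partial\Omega$ be closed (the clamped part), let $f$ be a finite $\R^n$-valued measure on $\overline\Omega$ (the load), and let $j$ be a positive definite quadratic form on symmetric $n\times n$ matrices (the complementary energy density). One minimizes the compliance
\begin{equation}\label{mop}
\int j(\sigma)\,dm\qquad\text{subject to}\qquad-\operatorname{div}(\sigma m)=f\quad\text{in }\R^n\setminus\Sigma
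\end{equation}
over probability measures $m$ on $\overline\Omega$ and symmetric stress fields $\sigma\in L^2(m)$.

\begin{cor}[optimal mass distributions]\label{mass}
Let $(m,\sigma)$ solve \eqref{mop}, with positive minimal value. Let $U\subset\Omega$ be an open set in which $f$ is real analytic, for instance zero. Then there is an open set $U_0\subset U$ on which $m$ has a positive real analytic density and $\sigma$ is real analytic and invertible. Moreover, $\det\sigma=0$ holds $m$-a.e. in $U\setminus U_0$.
\end{cor}

In the plane this says that, within $U$, an optimal structure consists of an analytic sheet and of material under uniaxial stress.

\begin{cor}[maps of least gradient]\label{lg}
Let $\rho$ be a regular norm on $\R^{N\times n}$. Let $u\in BV_{\rm loc}(\Omega;\R^N)$ minimize $\int\rho(Du)$ under compactly supported perturbations. If
\begin{equation}\label{diff}
\lim_{r\to0}r^{-n-1}\int_{B_r(x)}|u(y)-c-P(y-x)|\,dy=0
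\end{equation}
for some $c\in\R^N$ and some $P$ of rank at least two, then $u$ is real analytic near $x$. Outside the open set of such points, the polar of $Du$ has rank one $|Du|$-a.e.
\end{cor}

\section{Outline of the paper}

Section \ref{aux} contains the linear tools and the inequality of Korn type, Lemma \ref{korn}, on which the paper rests. Theorem \ref{main} is then proved in two stages.
\begin{enumerate}
\item In Section \ref{loc} we compare a minimizer with its low frequency part. Together with Lemma \ref{korn} this gives a Caccioppoli inequality for the full excess, including the degenerate directions (Lemma \ref{cacc}). We also identify the linearized system (Lemma \ref{lin}).
\item In Section \ref{part} we deduce the decay of the excess (Lemma \ref{decay}), H\"older continuity (Lemma \ref{eps}) and higher regularity (Lemma \ref{high}). The theorem and its corollaries follow.
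\end{enumerate}
The proofs of the three linear lemmas are postponed to Section \ref{app}.

\section{Auxiliary results}\label{aux}

We measure oscillations by the convex function $V(z)=\sqrt{1+|z|^2}-1$. For $t\ge0$ it satisfies
\begin{equation}\label{V}
\begin{gathered}
\tfrac13\min(|z|,|z|^2)\le V(z)\le\min(|z|,|z|^2),\qquad|z|\le1+V(z),\\
V(tz)\le\max(t,t^2)V(z),\qquad V(z+z')\le2V(z)+2V(z').
\end{gathered}
\end{equation}
Let $G\ge0$ be convex with linear growth and $G(0)=0$, and let $\varphi$ be a probability density. Jensen's inequality and $G(z+z')\le G(z)+G^\infty(z')$ give $\int G(\varphi*\nu)\le\int G(\nu)$. By \eqref{V}, every integrable matrix-valued kernel $\mathsf k$ therefore satisfies
\begin{equation}\label{young}
\int_{\R^n}V(\mathsf k*\nu)\le\max\big(\|\mathsf k\|_1,\|\mathsf k\|_1^2\big)\int_{\R^n}V(\nu).
\end{equation}

For $\xi\ne0$ let $\Pi(\xi)$ be the orthogonal projection onto $\ker\cA(\xi)$, and let $Q(\xi)=I-\Pi(\xi)$. A Fourier multiplier and its symbol are denoted by the same letter. The first lemma is the construction of potentials due to Rai\c{t}\u{a} \cite{Ra}.

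\begin{lem}\label{pot}
There is a real homogeneous polynomial $a$ of even degree $l\ge2$, positive on $\R^n\setminus\{0\}$, such that $\cB=a\Pi$ and $\cC=aQ$ are polynomials. The corresponding differential operators satisfy $\cA\cB=0$, and $\cC v=0$ in any open set in which $\cA v=0$.
\end{lem}

Both operators are real and formally self-adjoint. Fix a real even $\psi\in C_c^\infty(\R^n)$ that equals $1$ near the origin, and let $S_\delta$ be the multiplier $\psi(\delta\xi)$. The $L^1$ norm of its kernel does not depend on $\delta$.

\begin{lem}[high frequencies]\label{hf}
Let $v$ be a finite measure on $B_1$ with $\cA v=0$, let $\zeta\in C_c^\infty(B_1)$ and $0<\delta\le1$. Let $e$ be either $(I-S_\delta)Q(\zeta v)$ or $\partial^\alpha(I-S_\delta)a^{-1}(\zeta v)$ with $|\alpha|<l$. Then $e\in L^1(\R^n)$ and
\[
\|e\|_1\le C|v|(B_1),\qquad\int_{\R^n}V(e)\le C\delta\int_{B_1}V(v),
\]
with $C$ independent of $v$ and $\delta$.
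\end{lem}

Let $H$ be a symmetric matrix with $Hz\cdot z>0$ on $\Lambda\setminus\{0\}$. Then
\begin{equation}\label{inv}
Q(\xi)+\Pi(\xi)H\quad\text{is invertible for all }\xi\ne0.
\end{equation}
Indeed, a vector $z$ in its kernel satisfies $Qz=0$ and $\Pi Hz=0$. Hence $z\in\Lambda$ and $Hz\cdot z=\Pi Hz\cdot z=0$, so $z=0$. Thus $\cL_H=\cC+\cB H$ is a determined elliptic system of order $l$. We need its interior estimates and a pointwise Schauder estimate of the type introduced in \cite{CZ}.

\begin{lem}[linear systems]\label{sys}
Let $\cH$ be a compact set of such matrices and let $h\in L^1(B_1)$.
\begin{enumerate}
\item[(i)] If $\cL_Hh=0$ for some $H\in\cH$, then $h$ is smooth in $B_{1/2}$ and $\sup_{B_{1/2}}(|h|+|\nabla h|)\le C(\cH)\|h\|_1$.
\item[(ii)] Let $s>0$ be noninteger and $C_0>0$. Suppose that for each $y\in B_{1/2}$ there are $H_y\in\cH$, a function $f_y$ and a polynomial $q_y$, of degree less than $s$ and with coefficients bounded by $C_0$, such that
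\[
\cL_{H_y}h=\cB f_y\quad\text{and}\quad|f_y(x)-q_y(x)|\le C_0|x-y|^s\qquad\text{in }B_1.
\]
Then $h$ belongs to the H\"older space $C^s(B_{1/2})$.
\end{enumerate}
\end{lem}

Until the end of Section \ref{loc} we fix a compact set $K\subset\cE$, and constants may depend on $\cA$, $F$ and $K$. For $(x,P)\in K$ put
\begin{equation}\label{G}
G(z)=F(x,P+z)-F(x,P)-F_z(x,P)\cdot z,\qquad H=F_{zz}(x,P).
\end{equation}
The function $G$ is convex and $2L$-Lipschitz, and $H\ge0$. There are $s_0\in(0,1]$ and a nondecreasing function $\omega$ with $\omega(0+)=0$, common to all $(x,P)\in K$, such that
\begin{equation}\label{taylor}
|G(z)-\tfrac12Hz\cdot z|\le\omega(|z|)|z|^2\qquad\text{for }|z|\le s_0.
\end{equation}
Moreover, for all $z$,
\begin{equation}\label{side}
0\le G(z)\le CV(z),\qquad|z|\le C\big(1+G(z)\big)+b\cdot z,
\end{equation}
where $b=LF_z(x,P)$, so that $|b|\le L^2$. The last inequality is a restatement of the lower bound in \eqref{h2}. It is the one-sided bound mentioned in the Introduction.

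\begin{lem}[inequality of Korn type]\label{korn}
Let $\nu$ be a compactly supported measure on $\R^n$ such that $Q\nu\in L^1+L^2$. Then
\begin{equation}\label{kornineq}
\int_{\R^n}V(\nu)\le C\int_{\R^n}G(\nu)+C\int_{\R^n}V(Q\nu).
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi\in C_c^\infty(\R^n)$ be a probability density that is positive on $\overline{B_1}$, and put $\varphi_t=t^{-n}\varphi(\cdot/t)$. Convolution with $\varphi_t$ commutes with $Q$ and does not increase the right-hand side of \eqref{kornineq}. The left-hand side is weakly$^*$ lower semicontinuous. So we may assume $\nu\in C_c^\infty$. Let $M$ be the Hardy--Littlewood maximal operator, and set
\[
\nu^*=\sup_{t>0}|\varphi_t*\nu|\ge|\nu|,\qquad f=(H\nu,Q\nu),\qquad J=\int V(f).
\]

\emph{Step 1: bounded values.} By \eqref{inv},
\[
\nu=(Q+\Pi H)^{-1}(\Pi H\nu+Q\nu)=Tf,
\]
where $T$ is a multiplier that is homogeneous of degree zero and smooth on the unit sphere, uniformly over $K$. The operator $T_*g=\sup_t|\varphi_t*Tg|$ is bounded on $L^2$, because $T_*g\le CM(Tg)$. The gradient of the kernel of $g\mapsto\varphi_t*Tg$ is bounded by $C|y|^{-n-1}$, uniformly in $t$. By the vector-valued Calder\'on--Zygmund theorem \cite[Chapter I]{St93}, these two properties imply that $T_*$ is of weak type $(1,1)$.

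Split $f=f_1+f_2$ with $f_1=f\mathbf 1_{\{|f|>1\}}$. Then $\|f_1\|_1+\|f_2\|_2^2\le3J$ and $\nu^*\le T_*f_1+T_*f_2$. Therefore
\begin{equation}\label{small}
\int\min(\nu^*,1)^2\le4\int_0^1t\,|\{T_*f_1>t\}|\,dt+2\|T_*f_2\|_2^2\le CJ.
\end{equation}

\emph{Step 2: large values.} Insert $\nu$ in the last inequality of \eqref{side} and convolve with $\varphi_t$. The term $b\cdot z$ is linear, so it contributes $b\cdot(\varphi_t*\nu)\le|b|\nu^*$. Hence
\[
M(|\nu|)\le C\sup_{t>0}\varphi_t*|\nu|\le C_1\big(1+M(G(\nu))+\nu^*\big).
\]
The weak type inequality for $M$ and \eqref{small} give
\[
|\{M(|\nu|)>3C_1\}|\le|\{M(G(\nu))>1\}|+|\{\nu^*>1\}|\le C\int G(\nu)+CJ.
\]
Next we use the reverse inequality of \cite{St69},
\[
\int_{\{|\nu|>A\}}|\nu|\le2^nA\,|\{M(|\nu|)>c_nA\}|\qquad(A>0).
\]
It holds because the Calder\'on--Zygmund cubes of $|\nu|$ at height $A$ cover $\{|\nu|>A\}$ up to a null set, and the mean of $|\nu|$ on each of them lies in $(A,2^nA]$. Choose $A=\max(1,3C_1/c_n)$. With \eqref{small} we obtain
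\begin{equation}\label{pre}
\int V(\nu)\le A^2\int\min(\nu^*,1)^2+\int_{\{|\nu|>A\}}|\nu|\le C_2\int\big(G(\nu)+V(H\nu)+V(Q\nu)\big).
\end{equation}

\emph{Step 3: absorption.} We claim that for every $\varepsilon\in(0,1)$,
\begin{equation}\label{abs}
V(Hz)\le\varepsilon V(z)+C(\varepsilon)G(z)\qquad\text{for all }z\in\R^d.
\end{equation}
This is clear if $|Hz|\le\varepsilon|z|$. Otherwise $H\ge0$ gives $Hz\cdot z\ge c|Hz|^2\ge c\varepsilon^2|z|^2$, with $c=c(K)>0$. Choose $s\in(0,s_0]$ with $\omega(s)\le c\varepsilon^2/4$. If $|z|\le s$, then \eqref{taylor} gives $G(z)\ge c\varepsilon^2|z|^2/4$. If $|z|>s$, convexity gives
\[
G(z)\ge\frac{|z|}{s}\,G\Big(\frac{sz}{|z|}\Big)\ge\frac{c\varepsilon^2s}{4}|z|.
\]
In both cases $V(Hz)\le CV(z)\le C(\varepsilon)G(z)$, which proves \eqref{abs}. Use it in \eqref{pre} with $\varepsilon\le1/(2C_2)$. Since $\int V(\nu)$ is finite, \eqref{kornineq} follows.
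\end{proof}

\begin{rem}
If $\nu\in C_c^\infty$ is a variation, then $Q\nu=0$, and \eqref{kornineq} reads
\[
\int\big(F(x,P+\nu(y))-F(x,P)\big)\,dy\ge\frac1C\int V(\nu).
\]
So for our integrands \eqref{LH} implies strong $\cA$-quasiconvexity at $P$. A regular norm has this property at every $P\notin\Lambda$.
\end{rem}

\section{Local estimates}\label{loc}

From now on $\mu$ is a local minimizer. For $(x,P)\in K$ and $B_r(x)\Subset\Omega$ we consider the $\cA$-free measure $v=\mu_{x,r}-P$ on $B_1$ and the \emph{excess}
\[
\Phi=\Phi(x,r,P)=\int_{B_1}V(v)=r^{-n}\int_{B_r(x)}V(\mu-P).
\]
By \eqref{V}, $|v|(B_1)\le C(1+\Phi)$. Freeze the first argument of $F$ at $x$ by means of \eqref{h3}, and let $G$ be as in \eqref{G}. Linear terms do not change under variations, since $\nu(B_1)=0$. Minimality therefore gives
\begin{equation}\label{amin}
\int_{B_1}G(v)\le\int_{B_1}G(v+\nu)+Cr^{2\beta}\big(1+\Phi+|\nu|(B_1)\big)
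\end{equation}
for every variation $\nu$ in $B_1$.

Fix two cutoff functions with values in $[0,1]$: $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{3/4}$, and $\eta\in C_c^\infty(B_{3/4})$ with $\eta=1$ on $B_{1/2}$.

\begin{lem}[Caccioppoli inequality]\label{cacc}
For all $\delta\in(0,1)$,
\[
\Phi(x,r/2,P)\le C\big(\|S_\delta(\chi v)\|_2^2+\|S_\delta(\eta v)\|_2^2\big)+C\sqrt\delta\,\Phi+Cr^{2\beta}(1+\Phi),
\]
where $C$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Put $w=(I-S_\delta)a^{-1}(\chi v)$ and $\nu=-\cB(\eta w)$. Since $\cB a^{-1}=I-Q$, we have
\[
\cB w=\chi v-S_\delta(\chi v)-(I-S_\delta)Q(\chi v).
\]
Thus $v+\nu=\tilde v+e$, where
\[
\tilde v=(1-\eta)v+\eta S_\delta(\chi v),\qquad e=\eta(I-S_\delta)Q(\chi v)-\big(\cB(\eta w)-\eta\cB w\big).
\]
The commutator in $e$ involves only derivatives of $w$ of order less than $l$. By Lemma \ref{hf}, \eqref{V} and \eqref{young}, $e$ is an integrable function, $\nu$ is a measure, and
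\[
\int_{B_1}V(e)\le C\delta\Phi,\qquad\int_{B_1}V(\tilde v)\le C\Phi,\qquad|\nu|(B_1)\le C(1+\Phi).
\]
Since $\eta w$ has compact support in $B_1$ and $\cA\cB=0$, the measure $\nu$ is a variation.

For $\tau\in(0,1)$, convexity, \eqref{side} and \eqref{V} give
\[
G(z+z')\le(1-\tau)G(z)+\tau G(z+z'/\tau)\le G(z)+C\tau V(z)+C\tau^{-1}V(z').
\]
Apply this with $z=\tilde v^a$, $z'=e$ and $\tau=\sqrt\delta$. The singular parts of $\tilde v$ and $\tilde v+e$ coincide. Using convexity once more, we get
\[
\int_{B_1}G(v+\nu)\le\int_{B_1}G(\tilde v)+C\sqrt\delta\,\Phi\le\int_{B_1}(1-\eta)G(v)+C\|S_\delta(\chi v)\|_2^2+C\sqrt\delta\,\Phi.
\]
Together with \eqref{amin} this yields
\begin{equation}\label{cacc1}
\int G(\eta v)\le\int\eta\,G(v)\le C\|S_\delta(\chi v)\|_2^2+C\sqrt\delta\,\Phi+Cr^{2\beta}(1+\Phi).
\end{equation}

Next, $Q(\eta v)=QS_\delta(\eta v)+(I-S_\delta)Q(\eta v)$ lies in $L^2+L^1$. By Plancherel's theorem and Lemma \ref{hf},
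\begin{equation}\label{cacc2}
\int V(Q(\eta v))\le2\|S_\delta(\eta v)\|_2^2+C\delta\Phi.
\end{equation}
Finally, $\Phi(x,r/2,P)\le2^n\int V(\eta v)$. Lemma \ref{korn} for the measure $\eta v$, with \eqref{cacc1} and \eqref{cacc2}, completes the proof.
\end{proof}

The low frequency terms are continuous under weak convergence. Let measures $v_j$ have bounded total variation on $B_1$ and converge weakly$^*$ to $h\in L^2(B_1)$. For $\zeta=\chi$ or $\zeta=\eta$, the Fourier transforms of $\zeta v_j$ are uniformly bounded and converge pointwise. Since $\psi$ has compact support, for fixed $\delta$ we get
\begin{equation}\label{low}
\lim_{j\to\infty}\|S_\delta(\zeta v_j)\|_2=\|S_\delta(\zeta h)\|_2\le\|\psi\|_\infty\|h\|_{L^2(B_1)}.
\end{equation}

\begin{lem}[linearization]\label{lin}
Let $(x_j,P_j)\to(x,P)$ in $K$, let $B_{r_j}(x_j)\Subset\Omega$, and put $v_j=\mu_{x_j,r_j}-P_j$ and $\kappa_j=\Phi(x_j,r_j,P_j)^{1/2}$. Assume that $0<\kappa_j\to0$ and $r_j^{2\beta}/\kappa_j^2\to0$. Then the measures $v_j/\kappa_j$ have bounded total variation on $B_1$. A subsequence converges weakly$^*$ to a function $h$ with
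\[
\|h\|_{L^2(B_1)}^2\le3,\qquad\cL_Hh=0\quad\text{in }B_1,\qquad H=F_{zz}(x,P).
\]
\end{lem}

\begin{proof}
We may assume $\kappa_j\le1$. Let $E_j=\{y\in B_1:|v_j^a(y)|\le\kappa_j^{1/4}\}$ and $h_j=\kappa_j^{-1}v_j^a\mathbf 1_{E_j}$. From \eqref{V},
\[
\|h_j\|_2^2\le3,\qquad|B_1\setminus E_j|\le3\kappa_j^{3/2},\qquad|v_j-\kappa_jh_j|(B_1)\le3\kappa_j^{7/4}.
\]
So the total variations are bounded. Along a subsequence $h_j\rightharpoonup h$ in $L^2$, and $v_j/\kappa_j$ has the same limit. Hence $\cA h=0$, and so $\cC h=0$.

Let $w=\cB\zeta$ with $\zeta\in C_c^\infty(B_1;\R^d)$, and let $G_j$, $H_j$ be given by \eqref{G} at $(x_j,P_j)$. Inequality \eqref{amin} with $\nu=\kappa_jw$ gives
\[
\int_{B_1}\big(G_j(v_j^a+\kappa_jw)-G_j(v_j^a)\big)\,dy\ge-o(\kappa_j^2).
\]
As $G_j$ is $2L$-Lipschitz, the set $B_1\setminus E_j$ contributes $O(\kappa_j^{5/2})$. On $E_j$ both arguments of $G_j$ tend to zero uniformly. By \eqref{taylor} and the $L^2$ bound on $h_j$, this set contributes
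\[
\kappa_j^2\int_{E_j}\big(H_jh_j\cdot w+\tfrac12H_jw\cdot w\big)\,dy+o(\kappa_j^2).
\]
Hence $\int(Hh\cdot w+\frac12Hw\cdot w)\ge0$. Replacing $w$ by $tw$ and letting $t\to0^\pm$, we find $\int Hh\cdot\cB\zeta=0$. Thus $\cB(Hh)=0$.
\end{proof}

\section{Partial regularity}\label{part}

We begin with one step of excess decay.

\begin{lem}\label{decay}
Let $K\subset\cE$ be compact. There is a constant $C_*$ such that for each $\theta\in(0,\frac14)$ there is $\varepsilon>0$ with the following property. If $(x,P)\in K$, $B_r(x)\Subset\Omega$ and $\Phi(x,r,P)\le\varepsilon$, then some $P'\in\R^d$ satisfies
\[
|P'-P|\le C_*\Phi(x,r,P)^{1/2},\qquad\Phi(x,\theta r,P')\le C_*\theta^2\Phi(x,r,P)+\theta^{-n}\varepsilon^{-1}r^{2\beta}.
\]
\end{lem}

\begin{proof}
If $r^{2\beta}\ge\varepsilon\Phi(x,r,P)$, one can take $P'=P$. Suppose that the assertion fails for some $\theta$, with $C_*$ to be fixed below. Taking $\varepsilon=1/j$ and passing to a subsequence, we obtain counterexamples $(x_j,r_j,P_j)$ that satisfy the hypotheses of Lemma \ref{lin}. Let $h$ be the limit given by that lemma. By Lemma \ref{sys}(i),
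\[
\sup_{B_{1/2}}(|h|+|\nabla h|)\le C_3=C_3(K).
\]
Put $P_j'=P_j+\kappa_jh(0)$. For large $j$, the pairs $(x_j,P_j')$ lie in a fixed compact neighbourhood $K'\subset\cE$ of $K$.

The measures $(\mu_{x_j,2\theta r_j}-P_j')/\kappa_j$ have bounded total variation on $B_1$. They converge weakly$^*$ to $h(2\theta\,\cdot)-h(0)$, which is bounded by $2C_3\theta$. By \eqref{V}, $\Phi(x_j,2\theta r_j,P_j')\le C(\theta)\kappa_j^2$. Apply Lemma \ref{cacc}, for the set $K'$, on the balls $B_{2\theta r_j}(x_j)$, and use \eqref{low}. This gives
\[
\limsup_{j\to\infty}\kappa_j^{-2}\Phi(x_j,\theta r_j,P_j')\le C_4\theta^2+C(\theta)\sqrt\delta,
\]
where $C_4$ depends on neither $\theta$ nor $\delta$. Let $\delta\to0$. For $C_*>\max(C_3,C_4)$ and large $j$, the vector $P_j'$ has both required properties, a contradiction.
\end{proof}

\begin{lem}\label{eps}
For each $(x_0,P_0)\in\cE$ there is $\varepsilon_0>0$ such that $r\le\varepsilon_0$ and $\Phi(x_0,2r,P_0)\le\varepsilon_0$ imply $B_r(x_0)\subset\Omega_0$ and $\mu\in C^{0,\beta}(B_r(x_0))$.
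\end{lem}

\begin{proof}
Choose $s>0$ with $K=\overline{B_s(x_0)}\times\overline{B_s(P_0)}\subset\cE$. Fix $\theta\in(0,\frac14)$ with $C_*\theta^2\le\frac12\theta^{2\beta}$, and take $\varepsilon$ from Lemma \ref{decay}. Put
\[
D=\max\big(2^n\Phi(x_0,2r,P_0),\ 2\theta^{-n-2\beta}\varepsilon^{-1}r^{2\beta}\big).
\]
If $\varepsilon_0$ is small, then $2r<s$, $D\le\varepsilon$ and $C_*D^{1/2}\le(1-\theta^\beta)s$.

Let $x\in B_r(x_0)$, so that $\Phi(x,r,P_0)\le D$. By induction, Lemma \ref{decay} produces $P_i\in\overline{B_s(P_0)}$ with
\[
\Phi(x,\theta^ir,P_i)\le D\theta^{2\beta i},\qquad|P_{i+1}-P_i|\le C_*D^{1/2}\theta^{\beta i}.
\]
Let $P(x)=\lim_iP_i$. By \eqref{V}, $\Phi(x,t,P(x))\le C(t/r)^{2\beta}$ for all $t\le r$. The inequality $|z|\le\tau+3V(z)/\tau$, with $\tau=(t/r)^\beta\le1$, now gives
\begin{equation}\label{camp}
|\mu-P(x)|(B_t(x))\le Ct^n(t/r)^\beta\qquad\text{for }x\in B_r(x_0),\ 0<t\le r.
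\end{equation}
In particular, $|\mu|$ has finite upper density at every point of $B_r(x_0)$. So $\mu$ is absolutely continuous there, and its density is $P(\cdot)$.

If $x,x'\in B_r(x_0)$ and $t=2|x-x'|\le r$, use \eqref{camp} at both points and integrate over $B_{t/2}(x)\subset B_t(x)\cap B_t(x')$. This gives $|P(x)-P(x')|\le C(t/r)^\beta$. Finally, $(x,P(x))\in K\subset\cE$.
\end{proof}

\begin{lem}\label{high}
Let $\mu\in C^{0,\beta}_{\rm loc}(U)$ for an open set $U\subset\Omega_0$. If $F$ is smooth, respectively real analytic, near $\{(x,\mu(x)):x\in U\}$, then $\mu$ is smooth, respectively real analytic, in $U$.
\end{lem}

\begin{proof}
The variations $t\cB\zeta$ with $t\to0$ give $\cB[F_z(x,\mu)]=0$. Since also $\cC\mu=0$,
\begin{equation}\label{EL}
\cC\mu+\cB[F_z(x,\mu)]=0\qquad\text{in }U.
\end{equation}
Suppose that $\mu\in C^s_{\rm loc}(U)$ for some noninteger $s>0$, and let $s'\in(s,s+\min(s,1)]$ be noninteger. Work in a ball compactly contained in $U$. For $y$ in this ball put
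\[
H_y=F_{zz}(y,\mu(y)),\qquad R_y(x,z)=H_yz-F_z(x,z),\qquad f_y(x)=R_y(x,\mu(x)).
\]
Then \eqref{EL} reads $\cL_{H_y}\mu=\cB f_y$.

Let $p_y$ be the Taylor polynomial of $\mu$ at $y$ of degree $\lfloor s\rfloor$. Since $\partial_zR_y(y,\mu(y))=0$, for $x$ near $y$ we have, uniformly in $y$,
\[
|f_y(x)-R_y(x,p_y(x))|\le C|x-y|^{\min(s,1)}|\mu(x)-p_y(x)|\le C|x-y|^{s'}.
\]
The function $R_y(x,p_y(x))$ is smooth near $y$, with uniform bounds. Let $q_y$ be its Taylor polynomial at $y$ of degree $\lfloor s'\rfloor$. Then $|f_y(x)-q_y(x)|\le C|x-y|^{s'}$ near $y$, and hence in the whole ball, because $f_y$ and $q_y$ are bounded. After rescaling, Lemma \ref{sys}(ii) gives $\mu\in C^{s'}_{\rm loc}(U)$. Starting from $s=\beta$ and iterating, we obtain $\mu\in C^\infty(U)$.

Now \eqref{EL} is a quasilinear system of $d$ equations for $d$ unknowns. Its principal symbol at $y$ is $\cL_{H_y}(\xi)$, which is invertible for real $\xi\ne0$. By Morrey's theorem \cite{Mo}, a smooth solution of a real analytic system that is elliptic along this solution is real analytic.
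\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under the hypothesis of (i), the measures $\mu_{x,r_j}-P$ have bounded total variation on $B_1$ and tend weakly$^*$ to zero. In particular, $\Phi(x,r_j,P)$ is bounded. Lemma \ref{cacc} and \eqref{low} give $\limsup_j\Phi(x,r_j/2,P)\le C\sqrt\delta$ for every $\delta$. So Lemma \ref{eps} applies for large $j$. Hence $x\in\Omega_0$, and $\mu$ is of class $C^{0,\beta}$ near $x$.

By the differentiation theorem for measures, $\mu_{x,r}\to\mu^a(x)$ for almost every $x$, which completes (i). Each $x\in\Omega_0$ satisfies the hypothesis of (i) with $P=\mu(x)$, and this gives (ii). Part (iii) is Lemma \ref{high}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tv}]
The measure $\mu=\lambda-g$ is a local minimizer for $F(x,z)=\rho(z+g(x))$, which satisfies \eqref{h1}--\eqref{h3} on each ball compactly contained in $\Omega$. For $z\ne0$, the line $\ker\rho''(z)=\R z$ meets $\Lambda\setminus\{0\}$ exactly when $z\in\Lambda$. Therefore
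\[
\cE=\{(x,P):P+g(x)\notin\Lambda\}.
\]
By Theorem \ref{main}, $\lambda$ is real analytic on $\Omega_0$ and $\lambda^a\in\Lambda$ a.e. in $\Omega\setminus\Omega_0$. It remains to consider $\lambda^s=\mu^s$. By \cite{DR}, the polar of an $\cA$-free measure $\mu$ lies in $\Lambda$ at $|\mu^s|$-almost every point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mass}]
We first recall the reduction from \cite{BB}. Put $\rho=\sqrt{2j}$, $\lambda=\sigma m$ and $I=\int\rho(\lambda)$. Let $\lambda'$ be any finite symmetric matrix-valued measure on $\overline\Omega$ with $-\operatorname{div}\lambda'=f$ outside $\Sigma$. Then $I'=\int\rho(\lambda')>0$, since the minimal value is positive. The pair $m'=\rho(\lambda')/I'$, $\sigma'=d\lambda'/dm'$ is admissible in \eqref{mop}, and $\rho(\sigma')=I'$. By the Cauchy--Schwarz inequality and optimality,
\[
I^2\le\int\rho(\sigma)^2\,dm\le(I')^2.
\]
So $\lambda$ minimizes $\int\rho(\lambda')$. The choice $\lambda'=\lambda$ shows that $\rho(\sigma)=I$ holds $m$-a.e., that is, $m=\rho(\lambda)/I$.

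The divergence on symmetric matrices has constant rank $n$, and its wave cone is $\{\det=0\}$. In each coordinate cube contained in $U$ we have $-\operatorname{div}g=f$ for the real analytic diagonal field with entries $g_{ii}=-\int f_i\,dx_i$. Apply Corollary \ref{tv} in countably many cubes covering $U$, and let $U_0$ be the union of the regular sets. On $U_0$ the field $\lambda$ is analytic and invertible, so $m=\rho(\lambda)/I$ and $\sigma=I\lambda/\rho(\lambda)$ are analytic. On $U\setminus U_0$ the stress $\sigma$ is a multiple of the polar of $\lambda$, which is a singular matrix $m$-a.e.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lg}]
The row-wise curl has constant rank, and its wave cone consists of the matrices of rank at most one. As $n\ge2$, each variation in a ball is the derivative of a $BV$ map with compact support in that ball. So $Du$ is a local minimizer, and Corollary \ref{tv} applies. At points of $\Omega_0$, \eqref{diff} holds with $P$ of rank at least two.

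Conversely, assume \eqref{diff} with such a $P$. Compare $u$ with $u-\zeta(u-c)$, where $\zeta$ is a cutoff between $B_r(x)$ and $B_{2r}(x)$. For small $r$ this gives
\[
\int_{B_r(x)}\rho(Du)\le\frac Cr\int_{B_{2r}(x)}|u-c|\le Cr^n.
\]
Hence the measures $(Du)_{x,r}$ are locally bounded. By \eqref{diff} they converge to $P$ in distributions, and so weakly$^*$. Theorem \ref{main}(i) gives $x\in\Omega_0$.
\end{proof}

\section{Conclusions}

For regular norms, Corollary \ref{tv} and Remark \ref{sharp} determine exactly the directions in which minimality forces regularity. They do not estimate the size of $\partial\Omega_0$, and they do not describe the geometry of the part of the minimizer that lies in the wave cone. For optimal structures, it would be natural to ask how the analytic body joins the material under degenerate stress.

Norms whose unit spheres have flat faces, such as the one in Michell's truss problem, satisfy \eqref{h1}--\eqref{h3}. Their elliptic set may however be empty, and then our theorem gives no information.

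\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma \ref{pot}]
Let $N(\xi)=\cA(\xi)^T\cA(\xi)$, and let $r_0\ge1$ be its rank for $\xi\ne0$. Then
\[
\det(N(\xi)-tI)=(-t)^{d-r_0}\pi(\xi,t)
\]
with a polynomial $\pi$. For $\xi\ne0$ we have $\pi(\xi,t)=\prod_{i=1}^{r_0}(\lambda_i(\xi)-t)$, where $\lambda_i(\xi)$ are the positive eigenvalues of $N(\xi)$. Put $a(\xi)=\pi(\xi,0)$. This polynomial is positive for $\xi\neq0$ and homogeneous of degree $l=2kr_0$.

The matrix $\pi(\xi,N(\xi))$ vanishes on the range of $N(\xi)$ and acts as $a(\xi)$ on $\ker N(\xi)=\ker\cA(\xi)$. So it equals $a\Pi$, which is therefore a polynomial annihilated by $\cA(\xi)$. Moreover, $aQ=\pi(\xi,0)I-\pi(\xi,N(\xi))=R(\xi)N(\xi)$ with a polynomial matrix $R$. Thus $\cC$ factors through $\cA$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hf}]
For $|\alpha|<l$, the symbol $\mathsf m(\xi)=(i\xi)^\alpha/a(\xi)$ is homogeneous of degree $|\alpha|-l\le-1$. Write
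\[
(1-\psi(\delta\xi))\,\mathsf m(\xi)=\sum_{j\ge0}\big(\psi(2^{-j-1}\delta\xi)-\psi(2^{-j}\delta\xi)\big)\,\mathsf m(\xi).
\]
The $j$th term is $(2^{-j}\delta)^{l-|\alpha|}$ times a dilate of one fixed function in $C_c^\infty$. So the kernel of $\partial^\alpha(I-S_\delta)a^{-1}$ has $L^1$ norm at most $C\delta$. For the second choice of $e$, both estimates now follow from Young's inequality, \eqref{young} and \eqref{V}.

Since $\cC v=0$, the Leibniz rule gives $\cC(\zeta v)=\sum_{|\alpha|<l}\partial^\alpha(c_\alpha v)$, with matrix-valued $c_\alpha\in C_c^\infty(B_1)$ that do not depend on $v$. Hence
\[
(I-S_\delta)Q(\zeta v)=\sum_{|\alpha|<l}\partial^\alpha(I-S_\delta)a^{-1}(c_\alpha v),
\]
and the same argument applies to each term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sys}]
Let $\chi$ be as in Section \ref{loc} and put $\Delta_t=S_t-S_{2t}$. In the sense of distributions,
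\begin{equation}\label{LP}
\chi h=S_1(\chi h)+\sum_{j\ge1}\Delta_{2^{-j}}(\chi h).
\end{equation}
Each derivative of the first term is bounded by $C\|h\|_1$.

Suppose that $\cL_Hh=\cB f$ in $B_1$, with $H\in\cH$ and $f\in L^1(B_1)$. Then
\[
\cL_H(\chi h)=\cB(\chi f)+\sum_{|\alpha|<l}\partial^\alpha g_\alpha,
\]
where $g_\alpha=0$ in $B_{3/4}$ and $\|g_\alpha\|_1\le C(\|h\|_1+\|f\|_1)$. Apply the multiplier $t^{|\gamma|}\partial^\gamma\Delta_t\cL_H^{-1}$, where $\gamma$ is a multi-index. By homogeneity,
\[
t^{|\gamma|}\partial^\gamma\Delta_t(\chi h)=\mathsf k_t*(\chi f)+\sum_{|\alpha|<l}t^{l-|\alpha|}\,\mathsf k^\alpha_t*g_\alpha,
\]
where $\mathsf k_t=t^{-n}\mathsf k(\cdot/t)$. For each $\gamma$, the kernels $\mathsf k$ and $\mathsf k^\alpha$ are bounded in the Schwartz class, uniformly for $H\in\cH$. Their Fourier transforms vanish near the origin, so all their moments are zero. Points of $B_{1/2}$ have distance at least $\frac14$ from the supports of the $g_\alpha$. For $y\in B_{1/2}$, $t\le1$ and any $N$ we therefore get
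\begin{equation}\label{piece}
t^{|\gamma|}|\partial^\gamma\Delta_t(\chi h)(y)|\le|\mathsf k_t*(\chi f)(y)|+C(N,\gamma)\,t^N(\|h\|_1+\|f\|_1).
\end{equation}
With $f=0$, summation in \eqref{LP} proves (i).

For (ii), use \eqref{piece} at the point $y$, with $H=H_y$ and $f=f_y$. Since $\chi=1$ on $B_{1/4}(y)$ and $\deg q_y<s$, we have $|\chi f_y-q_y|(x)\le C|x-y|^s$ on all of $\R^n$. As $\mathsf k_t*q_y=0$, it follows that
\[
|\partial^\gamma\Delta_t(\chi h)|\le C(\gamma)\,t^{s-|\gamma|}\qquad\text{in }B_{1/2}.
\]
So \eqref{LP} converges uniformly in $B_{1/2}$, together with its derivatives of order at most $\lfloor s\rfloor$. For $|\gamma|=\lfloor s\rfloor$, $\vartheta=s-\lfloor s\rfloor$ and $y,y'\in B_{1/2}$,
\[
|\partial^\gamma h(y)-\partial^\gamma h(y')|\le C\sum_{j\ge0}2^{-j\vartheta}\min\big(1,2^j|y-y'|\big)\le C|y-y'|^\vartheta.\qedhere
\]
\end{proof}

\end{document}
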